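\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\MI}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h^{\mathrm{top}}_\Sigma}
\newcommand{\hrok}{h^{\mathrm{Rok}}_G}

\title[Frequent and mean Li--Yorke chaos]
{Frequent and Mean Li--Yorke Chaos Along Any Infinite Sequence:
Sofic Entropy versus Rokhlin Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

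\begin{document}

\begin{abstract}
We show that an action with positive sofic entropy, or a free action with
positive Rokhlin entropy, has along every injective sequence a scrambled
Cantor set which is contracted as a whole, at every scale, on a set of times
of positive lower density. This density has an explicit lower bound in terms
of the entropy, and the separation times have positive upper density. For
every countably infinite amenable group, and more generally for sofic
approximations with a Haagerup-type property, we obtain mean Li--Yorke chaos
along every sequence of finite sets whose sizes tend to infinity.

The last conclusion fails for Rokhlin entropy. We construct a free mixing
subshift of positive Rokhlin entropy over a residually finite group which
has no mean proximal pair along a certain sequence. As a consequence, a free
action can have sofic entropy zero and positive Rokhlin entropy.
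\end{abstract}
\maketitle

\section{Introduction}

Positive entropy forces Li--Yorke chaos. This is due to Blanchard, Glasner,
Kolyada and Maass \cite{BGKM} for a single map, and to Kerr and Li
\cite{KL07,KL13} for amenable and sofic groups. Huang, Li and Ye \cite{HLY}
showed that for amenable groups the chaos can be observed along any
injective sequence $(s_i)$ chosen in advance. Liu
\cite[Theorems 1.1 and 1.3]{Liu} recently extended this to positive sofic
entropy and to free actions of positive Rokhlin entropy: there is
$\delta>0$ such that every such sequence admits a Cantor set on which
\begin{equation}\label{eq:LY}
 \liminf_{i\to\infty}\rho(s_ix,s_ix')=0,\qquad
 \limsup_{i\to\infty}\rho(s_ix,s_ix')>\delta\qquad(x\ne x').
\end{equation}

We ask how often the two behaviours in \eqref{eq:LY} can be made to occur.
Let $G$ be a countably infinite group acting continuously on a compact
metric space $(X,\rho)$. Write $\underline d$ and $\overline d$ for lower and
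upper density in $\mathbb N$, and $N(\eps)$ for the least number of sets of
diameter at most $\eps$ that cover $X$. A \emph{schedule} is a finite or
infinite family of pairs $(\eps_j,t_j)$ with $\eps_j>0$ and $0<t_j\le1$. Its
\emph{cost} is
\[
 \tau=\sum_j t_j\log N(\eps_j).
\]
There are schedules with $\eps_j\to0$ and arbitrarily small cost.

\begin{theorem}\label{thm:sofic}
Let $\Sigma$ be a sofic approximation of $G$ with $\htop(X,G)>0$, and fix a
schedule of cost $\tau<\htop(X,G)$. Then, with $k=2$, there are disjoint
closed sets $A_1,\dots,A_k\subseteq X$ and $q>0$ with the following property.
For every injective sequence $(s_i)$ in $G$ there is a Cantor set
$K\subseteq X$ such that
\begin{equation}\label{eq:close}
 \underline d\{i:\diam(s_iK)\le\eps_j\}\ge t_j\qquad\text{for every }j,
\end{equation}
and, for all $r\geq2$, distinct $x_1,\dots,x_r\in K$ and
$a_1,\dots,a_r\in\{1,\dots,k\}$,
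\begin{equation}\label{eq:far}
 \overline d\{i:s_ix_b\in A_{a_b}\text{ for }1\le b\le r\}\ge qk^{-r}.
\end{equation}
Moreover, for any $k\ge2$ one may prescribe $A_1,\dots,A_k$ to be disjoint
closed neighbourhoods of the entries of a $\Sigma$-IE-tuple, provided that
$\tau$ is smaller than a positive constant depending on these sets.
\end{theorem}

Taking $\eps_j\to0$ gives \eqref{eq:LY}, for any $\delta$ smaller than the
distance between the entries of a $\Sigma$-IE-pair. Taking $k=r$ gives
scrambled sets of order $r$. The averaging argument of \cite{Liu} produces
close visits of almost every pair with upper density about $1/N(\eps)$. In
\eqref{eq:close} the density is a lower density, it concerns the entire
Cantor set, and at a given scale it can be any $t\le 1$ with
$t\log N(\eps)<\htop(X,G)$. The proof uses neither Pinsker factors nor
relative mixing. We fix the values of the microstates on a random set of
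sites, as in the Singleton bound of coding theory, and find combinatorial
independence among the microstates that remain.

One would most like the close visits to have upper density one. This is
\emph{mean Li--Yorke chaos}. Downarowicz \cite{Dow} derived it from positive
entropy for a single map; see also \cite{HLY14,LQ}. Huang and Jin \cite{HJ}
and Liu, Xiao and Xu \cite[Theorem 1.7]{LXX} treated bi-orderable amenable
groups, with observation times that tend to infinity in the order. We know of
no earlier result for a general amenable group, even along F\o lner
sequences. We remove the restrictions on both the group and the times. The
proof applies to \emph{divisible} sofic approximations
(Definition~\ref{def:div}). These include all sofic approximations of
amenable groups, and some sofic approximations of free groups and of free
products of finite groups.

\begin{theorem}\label{thm:mean}
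Suppose that $G$ is amenable and the action has positive topological entropy
or, more generally, that $\htop(X,G)>0$ for a divisible sofic approximation
$\Sigma$. Let $A_1,\dots,A_k$, $k\ge2$, be disjoint closed neighbourhoods of
the entries of a $\Sigma$-IE-tuple. There is $q>0$ such that, for every
sequence of nonempty finite sets $F_n\subseteq G$ with $|F_n|\to\infty$, some
Cantor set $K\subseteq X$ satisfies
\[
 \liminf_{n\to\infty}\frac1{|F_n|}\sum_{g\in F_n}\diam(gK)=0
\]
and, for all $r\ge2$, distinct $x_1,\dots,x_r\in K$ and
$a_1,\dots,a_r\in\{1,\dots,k\}$,
\[
 \limsup_{n\to\infty}
 \frac{|\{g\in F_n:gx_b\in A_{a_b}\text{ for }1\le b\le r\}|}{|F_n|}
 \ge qk^{-r}.
\]
\end{theorem}

Such tuples exist for every $k$. With $F_n=\{s_1,\dots,s_n\}$ we obtain
\eqref{eq:LY} for the Ces\`aro averages of $\rho(s_ix,s_ix')$, again with
$\delta$ independent of the sequence.

Theorem~\ref{thm:sofic} has a counterpart for arbitrary countable groups,
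which strengthens \cite[Theorem 1.3]{Liu}.

\begin{theorem}\label{thm:rokhlin}
Let $\mu$ be an essentially free invariant probability measure on $X$, and
fix a schedule of cost $\tau<\hrok(X,\mu)$. There is $\delta>0$ such that
every injective sequence $(s_i)$ admits a Cantor set $K\subseteq X$
satisfying \eqref{eq:close} and
\[
 \overline d\{i:\rho(s_ix,s_ix')>\delta\}\ge\delta
 \qquad\text{for all distinct }x,x'\in K.
\]
\end{theorem}

Here positive density cannot be improved to upper density one.

\begin{theorem}\label{thm:counter}
For $k_0$ large enough, the residually finite group
$G=\mathop{*}_{k\ge k_0}(\mathbb Z/2)^k$ admits a subshift
$X\subseteq\{0,1\}^G$, an essentially free mixing measure $\mu$ on $X$ with
$\hrok(X,\mu)\ge1/256$, and an injective sequence $(s_i)$, such that
\[
 \liminf_{n\to\infty}\frac1n\sum_{i=1}^n\rho(s_ix,s_ix')>0
 \qquad\text{for all distinct }x,x'\in X.
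\]
\end{theorem}

Together, Theorems~\ref{thm:mean} and~\ref{thm:counter} give a negative
answer to the question, recorded in the introductions of \cite{Sew,AS},
whether Rokhlin entropy and sofic entropy agree for free actions whenever the
latter is not $-\infty$.

\begin{corollary}\label{cor:gap}
For the action in Theorem~\ref{thm:counter} there is a sofic approximation
$\Sigma$ with $h_{\Sigma,\mu}(X,G)=0<\hrok(X,\mu)$.
\end{corollary}

We do not know whether Theorem~\ref{thm:mean} holds for every sofic
approximation. Theorem~\ref{thm:counter} shows that this cannot be deduced
from mixing or from positivity of Rokhlin entropy alone.

\subsection*{Organization of the paper}
Section~\ref{sec:pre} fixes notation and extracts Cantor sets from measures.
Sections~\ref{sec:sofic}, \ref{sec:mean} and~\ref{sec:rokhlin} prove
Theorems~\ref{thm:sofic}, \ref{thm:mean} and~\ref{thm:rokhlin}.
Section~\ref{sec:counter} contains the counterexample and the proof of
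Corollary~\ref{cor:gap}.

\section{Preliminaries}\label{sec:pre}

Logarithms are natural. We write $H$ for Shannon entropy and $\MI$ for mutual
information, and put $\xi^F=\bigvee_{g\in F}g^{-1}\xi$ for a partition $\xi$.

\subsection{Sofic entropy and independence}
Let $\Sigma=(\sigma_n:G\to\operatorname{Sym}(V_n))$ be a sofic approximation,
put $d_n=|V_n|$, and abbreviate $\sigma_n(g)v$ to $gv$. Enumerate
$G=\{g_1,g_2,\dots\}$. The \emph{defect} of $\varphi:V_n\to X$ is
\[
 \dft\varphi=\sum_{m\ge1}\frac{2^{-m}}{d_n}
 \sum_{v\in V_n}\rho\bigl(g_m\varphi(v),\varphi(g_mv)\bigr).
\]
Let $M_n(\delta,\eta)$ be the largest size of a family of maps of defect at
most $\eta$ which is $\delta$-separated for
$\max_v\rho(\varphi(v),\varphi'(v))$. Then \cite{KL11,KL13}
\[
 \htop(X,G)=\sup_{\delta>0}\inf_{\eta>0}\limsup_{n\to\infty}
 d_n^{-1}\log M_n(\delta,\eta).
\]
For amenable $G$ this is the topological entropy \cite{KLam}. We pass to
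subsequences of $\Sigma$ without changing notation.

Put $[k]=\{1,\dots,k\}$. A point of $X^k$ is a \emph{$\Sigma$-IE-tuple} if,
for all neighbourhoods $A_1,\dots,A_k$ of its entries, there are $q_0>0$ and,
along a subsequence, sets $J_n\subseteq V_n$ with $|J_n|\ge q_0d_n$ and maps
$\varphi_{n,\omega}:V_n\to X$, $\omega\in[k]^{J_n}$, such that
\begin{equation}\label{eq:IE}
 \varphi_{n,\omega}(v)\in A_{\omega(v)}\quad(v\in J_n),\qquad
 \max_\omega\dft\varphi_{n,\omega}\to0 .
\end{equation}
If $\htop(X,G)>0$, then for every $k$ there is a $\Sigma$-IE-tuple with $k$
distinct entries \cite[Proposition 4.16 and Theorem 8.1]{KL13}.

Given disjoint closed sets $A_1,\dots,A_k$, define the \emph{label}
$\lambda(x)=a$ for $x\in A_a$. A random map $\varphi:V_n\to X$ is
\emph{uniform on $J$} if $\varphi(J)\subseteq\bigcup_aA_a$ and the labels
$\lambda(\varphi(v))$, $v\in J$, are independent and uniform in $[k]$. A
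uniformly random $\omega$ in \eqref{eq:IE} gives such a map.

A \emph{box} in $\{0,\dots,k\}^Z$ is a set
$\prod_{z\in Z}(\{0,\dots,k\}\setminus\{i_z\})$ with all $i_z\in[k]$.

\begin{lemma}[{\cite[Lemma 3.3]{KL07}}]\label{lem:KL}
For $k\ge2$ and $b>0$ there is $c>0$ with the following property. If $Z$ is
finite and at least $e^{b|Z|}$ boxes are needed to cover
$S\subseteq\{0,\dots,k\}^Z$, then $S|_W\supseteq[k]^W$ for some
$W\subseteq Z$ with $|W|\ge c|Z|$.
\end{lemma}

\subsection{From measures to Cantor sets}
Mycielski's theorem \cite{Myc} states that if $L$ is a perfect compact metric
space and $R_r\subseteq L^r$ is a dense $G_\delta$ for each $r\geq 2$, then
there is a Cantor set in $L$ all of whose $r$-tuples of distinct points lie
in $R_r$, for every $r$. As in \cite{BGKM,Liu}, we apply it to the support of
a measure.

\begin{lemma}\label{lem:cantor}
Let $A_1,\dots,A_k$, $k\ge2$, be disjoint closed sets, $\nu$ a probability
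measure on $X$, and $D_l\subseteq G$ finite sets with $|D_l|\to\infty$.
Suppose that $g\supp\nu\subseteq\bigcup_aA_a$ for $g\in D_l$, and
\[
 H_\nu\bigl((\lambda(gx))_{g\in D_l}\bigr)=(1-o(1))|D_l|\log k .
\]
Then $\supp\nu$ contains a Cantor set such that, for any distinct points
$x_1,\dots,x_r$ in it, the empirical distribution of
$(\lambda(gx_1),\dots,\lambda(gx_r))$, $g\in D_l$, tends to the uniform
distribution on $[k]^r$ along some subsequence of $l$.
\end{lemma}

\begin{proof}
Put $L=\supp\nu$. Let $U_{l,m}\subseteq L^r$ be the set of tuples whose
empirical distribution over $D_l$ is within $1/m$ of uniform in total
variation. It is open, because $x\mapsto\lambda(gx)$ is locally constant on
$L$ for $g\in D_l$. The tuples outside $U_{l,m}$ produce at most
$k^{(1-c)r|D_l|}$ words in $([k]^r)^{D_l}$ for large $l$, where
$c=c(k,r,m)>0$. Under $\nu^{\otimes r}$ the word has entropy
$(1-o(1))r|D_l|\log k$. Hence $\nu^{\otimes r}(U_{l,m})\to1$ as $l\to\infty$.

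The $G_\delta$ set $R_r=\bigcap_m\bigcup_{l\ge m}U_{l,m}$ therefore has full
measure, so it is dense in $L^r$. Since $R_2$ misses the diagonal, $L$ has no
isolated point. Now apply Mycielski's theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:sofic}}\label{sec:sofic}

Choose $u_n:V_n\to[0,1]$ such that, for uniform $v\in V_n$, the family
$(u_n(gv))_{g\in G}$ converges in law to a family of independent uniform
variables. Such maps exist: choose their values independently at random and
apply Chebyshev's inequality to the statistics of each finite window.

\subsection{Pinning the microstates}
Choose $j_n\to\infty$ so slowly that
\[
 \sum_{j\le j_n}|\{v:u_n(v)<t_j\}|\log N(\eps_j)\le(\tau+o(1))d_n .
\]
By the pigeonhole principle, any finite family $\Phi_n$ of maps $V_n\to X$
has a subfamily $\Phi_n'$ with $|\Phi_n'|\ge e^{-(\tau+o(1))d_n}|\Phi_n|$ and
\begin{equation}\label{eq:pin}
 \diam\{\varphi(v):\varphi\in\Phi'_n\}\le\eps_j
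 \qquad\text{whenever }j\le j_n\text{ and }u_n(v)<t_j .
\end{equation}
Given disjoint sets $A_1,\dots,A_k$, the \emph{code} of $\varphi$ is the word
$\lambda\circ\varphi$, where $\lambda$ is extended by $0$ outside
$\bigcup_aA_a$.

For the first assertion of the theorem, fix $\tau<h'<\htop(X,G)$. Along a
subsequence there are $\delta$-separated families $\Phi_n$ with
$|\Phi_n|\ge e^{h'd_n}$ whose defects tend uniformly to $0$. Choose finitely
many pairs of disjoint closed sets $(A^p_1,A^p_2)$, $1\le p\le P$, such that
the products $A_1^p\times A_2^p$ cover $\{(x,x'):\rho(x,x')\ge\delta\}$. For
each $p$, cover the corresponding codes of $\Phi_n'$ by as few boxes as
possible. Two distinct members of $\Phi_n'$ have, for some $p$, the symbols
$1$ and $2$ at a common site, so their $p$th codes lie in no common box. Thus
the product of the $P$ covering numbers is at least $|\Phi'_n|$. Along a
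subsequence, one fixed pair $(A_1,A_2)$ requires at least
$\exp((h'-\tau-o(1))d_n/P)$ boxes.

For the second assertion, let $\Phi_n$ be the family in \eqref{eq:IE} and
assume that $\tau<q_0\log\frac k{k-1}$. A box contains the codes of at most
$(k-1)^{|J_n|}$ of its $k^{|J_n|}$ members. So the codes of $\Phi_n'$ require
at least $\exp((q_0\log\frac k{k-1}-\tau-o(1))d_n)$ boxes.

In both cases Lemma~\ref{lem:KL} gives, along a subsequence, sets
$J'_n\subseteq V_n$ with $|J'_n|/d_n\to q>0$ on which $\Phi_n'$ realizes all
label patterns. Choosing one map for each pattern, we obtain a random element
$\varphi_n$ of $\Phi_n'$ that is uniform on $J_n'$.

\subsection{Passing to the limit}
For $v\in V_n$, let $\nu_v$ be the law of $(\varphi_n(gv))_{g\in G}$ on
$X^G$, and put $R_v=\{g:gv\in J_n'\}$ and $u_v=(u_n(gv))_{g\in G}$. For
uniform $v$, the triple $(\nu_v,R_v,u_v)$ is a random point of a compact
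metrizable space. Let $(\nu,R,u)$ be a limit in law along a subsequence. The
variables $u(g)$ are independent and uniform, and $\Pp(g\in R)=q$ for all
$g$.

Since the defects tend to $0$, we have $\E\int\rho(gz_e,z_g)\,d\nu(z)=0$ for
all $g$. So $\nu$ is almost surely carried by the points $(gx)_{g\in G}$, and
we regard it as a measure on $X$. Almost surely:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\diam(g\supp\nu)\le\eps_j$ whenever $u(g)<t_j$;
\item $\nu\bigl(\bigcap_{g\in F}g^{-1}A_{\omega(g)}\bigr)\ge k^{-|F|}$ for
all finite $F\subseteq R$ and $\omega\in[k]^F$.
\end{enumerate}
Indeed, for fixed $g,j$, or fixed $F,\omega$, each statement, expressed in
the coordinates $z_g$, defines a closed set of triples. Its probability at
stage $n$ tends to $1$. For (a) this follows from \eqref{eq:pin}. For (b) it
holds because $g\mapsto gv$ is injective on $F$ for all but $o(d_n)$ points
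$v$. As the $A_a$ are disjoint, equality holds in (b).

So far no sequence has been chosen. Let $(s_i)$ be injective. By the strong
law of large numbers, almost surely $\{i:u(s_i)<t_j\}$ has density $t_j$ for
every $j$. By Fatou's lemma, $\E\,\overline d\{i:s_i\in R\}\ge q$. Fix a
realization for which (a), (b) and the strong law hold and
$\overline d\{i:s_i\in R\}\ge q$. Choose $n_l\to\infty$ realizing this upper
density, and put $D_l=R\cap\{s_1,\dots,s_{n_l}\}$. By (b),
Lemma~\ref{lem:cantor} applies. It gives a Cantor set $K\subseteq\supp\nu$
satisfying \eqref{eq:far}, and (a) gives \eqref{eq:close}.\qed

\section{Proof of Theorem~\ref{thm:mean}}\label{sec:mean}

\subsection{Divisible sofic approximations}
The following is a probabilistic relative of the asymptotic coarse
embeddability studied in \cite{AF}.

\begin{definition}\label{def:div}
A sofic approximation is \emph{divisible} if for every finite $S\subseteq G$
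and $\theta>0$ there are random partitions of the sets $V_n$ with the
following property. Let $p_n(g)$ be the probability that $v$ and $gv$ lie in
the same class, where $v$ is uniform and independent of the partition. Then
\[
 \liminf_{n\to\infty}p_n(g)\ge1-\theta\quad(g\in S),\qquad
 \lim_{g\to\infty}\limsup_{n\to\infty}p_n(g)=0 .
\]
\end{definition}

Divisibility passes to subsequences. Pulling back the partitions shows that
it also passes to the product with any other sofic approximation.

\begin{proposition}\label{prop:div}
Every sofic approximation of an amenable group is divisible. Countable free
groups, and free products of countably many finite groups, admit divisible
sofic approximations.
\end{proposition}

\begin{proof}
Let $G$ be amenable and $F\subseteq G$ finite and nonempty. Order $V_n$
uniformly at random, and classify $v$ according to the first point of $Fv$.
Then $p_n(g)\to|F\cap Fg|/|F\cup Fg|$. This vanishes outside $F^{-1}F$, and
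it is close to $1$ on $S$ when $F$ is a suitable F\o lner set.

For the second statement we use the homology covers of \cite{AGS}. Let
$G=\mathop{*}_k\Gamma_k$ with $\Gamma_k$ finite, and let
$G_n=\mathop{*}_{k\le n}\Gamma_k$. Consider the tree in which each $g\in G_n$
is joined to the coset $\Gamma_kg$ by an edge of type $k$, for each $k\le n$.
The group $G_n$ acts on it from the right, freely on the edges. By residual
finiteness, there is a finite-index normal subgroup $N\le G_n$ such that the
edges within distance $n$ of $e$ have distinct images in the finite set
$\mathsf E$ of $N$-orbits of edges.

Let $\Psi(g)\in(\mathbb Z/2)^{\mathsf E}$ be the sum of the images of the
edges of the geodesic $[e,g]$. Then $\Psi(gy)=\Psi(g)+\Psi(y)$ for $y\in N$.
Hence $\Psi$ is defined on the finite set $V_n=G_n/\ker(\Psi|_N)$, on which
$G$ acts through the retraction $G\to G_n$. For fixed $h$ and large $n$, the
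vectors $\Psi(v)$ and $\Psi(hv)$ differ exactly on a copy of the edge set of
$[e,h]$, with types preserved. In particular these actions form a sofic
approximation.

Mark each element of $\mathsf E$ of type $k$ independently with probability
$1-e^{-\vartheta k}$, and classify $v$ by the marked coordinates of
$\Psi(v)$. Then $p_n(h)\to e^{-\vartheta\ell(h)}$, where $\ell(h)$ is the sum
of the types along $[e,h]$. Since $\ell(h)\to\infty$ as $h\to\infty$, a small
$\vartheta>0$ gives the required partitions. For a free group, use the Cayley
tree in the same way.
\end{proof}

\subsection{Microstates of maximal entropy}
Assume from now on that $\Sigma$ is divisible. Take $J_n$ as in
\eqref{eq:IE}, with $|J_n|/d_n\to q>0$. Choose finite Borel partitions
$Q_1\le Q_2\le\cdots$ of $X$ refining
$\{A_1,\dots,A_k,X\setminus\bigcup_aA_a\}$, with atoms of $Q_j$ of diameter at
most $1/j$. For a random map $\varphi$ on $V_n$, write $Q_j\varphi$ for the
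word listing the atoms that contain the points $\varphi(v)$. Put
\[
 \mathcal H(\varphi)=\frac1{d_n}\sum_{j\ge1}\gamma_jH(Q_j\varphi)\le1,
 \qquad \gamma_j=\frac{2^{-j}}{\log|Q_j|},
\]
and
\[
 \mathcal H_*=\inf_{\eta>0}\limsup_{n\to\infty}\,
 \sup\{\mathcal H(\varphi):\varphi\text{ is uniform on }J_n,\
 \E\dft\varphi\le\eta\}.
\]
Along a subsequence, choose $\varphi_n$ uniform on $J_n$ with
$\E\dft\varphi_n\to0$ and $\mathcal H(\varphi_n)\to\mathcal H_*$. For
$C\subseteq V_n$ set
\begin{align*}
 \partial C&=\sum_m\frac{2^{-m}}{d_n}
 |\{v:\mathbf 1_C(v)\ne\mathbf 1_C(g_mv)\}|,\\
 \MI_j(C)&=\MI\bigl(Q_j\varphi_n|_C\,;\,Q_j\varphi_n|_{V_n\setminus C}\bigr).
\end{align*}

\begin{lemma}\label{lem:split}
For every $j$ and $\eta>0$ there is $\theta>0$ such that, for all large $n$,
$\partial C\le\theta$ implies $\MI_j(C)\le\eta d_n$.
\end{lemma}

\begin{proof}
Let $\psi$ equal $\varphi_n$ on $C$ and an independent copy of $\varphi_n$
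off $C$. Then $\psi$ is uniform on $J_n$, and
$\E\dft\psi\le\E\dft\varphi_n+\diam(X)\,\partial C$. For small $\theta$ and
large $n$, the definition of $\mathcal H_*$ gives
$\mathcal H(\psi)\le\mathcal H(\varphi_n)+\gamma_j\eta$. On the other hand,
$H(Q_i\psi)=H(Q_i\varphi_n)+\MI_i(C)$ for every $i$, so
$\mathcal H(\psi)\ge\mathcal H(\varphi_n)+\gamma_j\MI_j(C)/d_n$.
\end{proof}

\subsection{Alternating close and separated windows}
Let $(F_n)$ be given. We choose, in the order $S_1,c_1,W_1,S_2,c_2,\dots$,
members $S_j,W_j$ of $(F_n)$ with increasing indices, and random colourings
$c_j:V_n\to[2^j]$, one for each $n$. The colourings are independent of
$\varphi_n$ and of the uniform point $v$. We require
\begin{gather}
 \sum_{i<j}|W_i|\log|Q_i|\le2^{-j}|S_j|,\label{eq:A}\\
 \limsup_n\Pp\bigl(c_j(gv)\ne c_j(v)\bigr)\le2^{-j}
 \qquad(g\in S_1\cup\dots\cup S_j),\label{eq:B}\\
 \limsup_n\frac{2^{j^2}}{d_n}\,\E\sum_{b\in[2^j]}\MI_j(c_j^{-1}(b))
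 \le2^{-j},\label{eq:C}\\
 \limsup_n\frac1{|W_j|}\sum_{g\in W_j}\Pp\bigl(c_j(gv)=c_j(v)\bigr)
 \le2^{1-j}.\label{eq:D}
\end{gather}
Condition \eqref{eq:A} holds if $S_j$ is large. To obtain $c_j$, give
independent uniform colours to the classes of a partition from
Definition~\ref{def:div}. A suitable choice of $S$ and $\theta$ there gives
\eqref{eq:B} and makes $\limsup_n\E\,\partial c_j^{-1}(b)$ as small as we
wish. Then \eqref{eq:C} follows from Lemma~\ref{lem:split}, Markov's
inequality and the bound $\MI_j(C)\le d_n\log|Q_j|$. Finally,
$\Pp(c_j(gv)=c_j(v))\le p_n(g)+2^{-j}$, so \eqref{eq:D} holds if $W_j$ is
large.

At stage $n$, consider the random objects
\begin{gather*}
 z_g=\varphi_n(gv),\qquad
 \kappa_j(g)=\text{the atom of $Q_j$ containing }z_g,\\
 R=\{g:gv\in J_n\},\qquad E_j=\{g:c_j(gv)\ne c_j(v)\}.
\end{gather*}
Pass to a joint limit in law, denoted by the same letters. In the limit,
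$z_g=gx$ for a random point $x$, and $gx\in\overline{\kappa_j(g)}$. Also
$\Pp(g\in R)=q$. For $g\in R$ the atom $\kappa_1(g)$ lies in some $A_a$, so
it determines $\lambda(gx)$. Put $\Lambda_l=(\lambda(z_g))_{g\in S_l\cap R}$.
Let $\mathcal B$ be the $\sigma$-algebra generated by all the variables
$R\cap S_j$, $E_j\cap W_j$ and $\kappa_j|_{E_j\cap W_j}$, $j\ge1$.

\begin{lemma}\label{lem:retain}
For every $l$,
$H(\Lambda_l\mid\mathcal B)\ge|S_l|\bigl(q\log k-2^{-l}(3+2\log k)\bigr)$.
\end{lemma}

\begin{proof}
Fix $M\ge l$. We first work at stage $n$, with the colourings fixed. For
$Z\subseteq V_n$, let $\lambda_Z$ be the word of labels of $\varphi_n$ on
$Z\cap J_n$. For $l-1\le j\le M$ and a list of colours $a=(a_l,\dots,a_j)$,
put
\[
 C_a=\bigcap_{i=l}^jc_i^{-1}(a_i),\qquad
 \zeta_a=\bigl(Q_i\varphi_n|_{\{c_i\ne a_i\}}\bigr)_{l\le i\le j},\qquad
 \Theta_j=\sum_aH(\lambda_{C_a}\mid\zeta_a).
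\]
For the empty list, $C_a=V_n$, so $\Theta_{l-1}=|J_n|\log k$.

Let $a=(a_l,\dots,a_{j-1})$, let $b\in[2^j]$, and put $B=c_j^{-1}(b)$. Since
$Q_j$ refines the earlier partitions, $\zeta_{ab}$ carries the same
information as the pair formed by $Q_j\varphi_n|_{V_n\setminus B}$ and the
part $\zeta_a|_B$ of $\zeta_a$ located in $B$. Both $\zeta_a|_B$ and
$\lambda_{C_{ab}}$ are functions of $Q_j\varphi_n|_B$. Hence
\[
 H(\lambda_{C_{ab}}\mid\zeta_{ab})
 \ge H\bigl(\lambda_{C_{ab}}\bigm|\zeta_a|_B\bigr)-\MI_j(B)
 \ge H(\lambda_{C_{ab}}\mid\zeta_a)-\MI_j(B).
\]
Sum over $b$, using subadditivity, and then over the at most $2^{j^2}$ lists
$a$. This gives $\Theta_j\ge\Theta_{j-1}-2^{j^2}\sum_b\MI_j(c_j^{-1}(b))$.
Averaging over the colourings and using \eqref{eq:C}, we get
\begin{equation}\label{eq:Theta}
 \E\,\Theta_M\ge d_n\bigl(q\log k-2^{1-l}-o(1)\bigr).
\end{equation}

Write $S=S_l$ and $c=(c_l,\dots,c_M)$. All but $o(d_n)$ points of $V_n$
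belong to exactly $|S|$ of the sets $Sv$, $v\in V_n$. Apply Shearer's
inequality to the sets $Sv\cap C_a$, conditionally on $\zeta_a$. When
$v\notin C_a$, bound the resulting term by $|Sv\cap C_a|\log k$. Summing over
$a$ yields
\begin{multline*}
 |S|\Theta_M\le\sum_{v}H(\lambda_{Sv}\mid\zeta_{c(v)})\\
 +|\{(g,v)\in S\times V_n:c(gv)\ne c(v)\}|\log k+o(d_n).
\end{multline*}
By \eqref{eq:B} and \eqref{eq:Theta}, the average of
$H(\lambda_{Sv}\mid\zeta_{c(v)})$ over $v$ and the colourings is at least
\begin{equation}\label{eq:lower}
 |S|\bigl(q\log k-2^{1-l}(1+\log k)\bigr)-o(1).
\end{equation}

Let $Y_M$ consist of $R\cap S_j$ and $E_j\cap W_j$ for $j\le M$, together
with $\kappa_j|_{E_j\cap W_j}$ for $l\le j\le M$. It is determined by $v$,
the colourings and $\zeta_{c(v)}$. So \eqref{eq:lower} is a lower bound for
$H(\Lambda_l\mid Y_M)$ at stage $n$. The pair $(\Lambda_l,Y_M)$ takes
finitely many values and converges in law, so the bound holds in the limit,
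without the $o(1)$. Now let $M\to\infty$. To reach $\mathcal B$, it remains
to condition on $\kappa_j|_{E_j\cap W_j}$ for $j<l$. By \eqref{eq:A} this
costs at most $2^{-l}|S_l|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $\nu$ be the conditional law of $x$ given $\mathcal B$. Almost surely,
$g\supp\nu\subseteq\bigcup_aA_a$ for $g\in S_l\cap R$, and
$\diam(g\supp\nu)\le1/j$ for $g\in E_j\cap W_j$. By \eqref{eq:D} and
Lemma~\ref{lem:retain}, the nonnegative variables
\[
 \frac{|W_j\setminus E_j|}{|W_j|}\qquad\text{and}\qquad
 \frac{|S_j\cap R|\log k-H_\nu(\Lambda_j)}{|S_j|}
\]
have summable expectations. So both tend to $0$ almost surely. The first
limit gives $|W_j|^{-1}\sum_{g\in W_j}\diam(g\supp\nu)\to0$. By Fatou's
lemma, $\limsup_j|S_j\cap R|/|S_j|\ge q$ with positive probability. Fix a
realization with all these properties, and apply Lemma~\ref{lem:cantor} to
the sets $S_j\cap R$ along a subsequence attaining this upper limit. The
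resulting Cantor set has both required properties. The amenable case is
included by Proposition~\ref{prop:div}.
\end{proof}

\section{Positive Rokhlin entropy}\label{sec:rokhlin}

Consider a p.m.p.\ action with $\sigma$-algebra of invariant sets
$\mathcal I$, and an invariant $\sigma$-algebra $\mathcal F$. The \emph{outer
Rokhlin entropy} $h(\xi\mid\mathcal F)$ of a family of sets $\xi$ is the
infimum of $H(\beta\mid\mathcal F\vee\mathcal I)$ over countable partitions
$\beta$ such that $\xi$ is measurable with respect to
$\mathcal F\vee\mathcal I$ and the translates of $\beta$. Taking all Borel
sets for $\xi$ and trivial $\mathcal F$ gives $\hrok$. We use three facts.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item If $(X,\mu)$ is essentially free, the Rokhlin entropy of its product
with the Bernoulli shift $[0,1]^G$, relative to $[0,1]^G$, equals
$\hrok(X,\mu)$ \cite[Corollary 1.3]{Sew}.
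\item If $\mathcal F=\mathcal F_0\subseteq\mathcal F_1\subseteq\cdots$ are
invariant and $\xi\subseteq\bigvee_i\mathcal F_i$, then
$h(\xi\mid\mathcal F)\le\sum_{i\ge1}h(\mathcal F_i\mid\mathcal F_{i-1})$
\cite[Corollary 1.5]{AS}.
\item If the factor defined by $\mathcal F$ is essentially free, then
$h(P\mid\mathcal F)\le H(P^F\mid\mathcal F)/|F|$ for every finite partition
$P$ and nonempty finite $F\subseteq G$. This is \cite[Theorem 1.5]{Sew},
applied to the factor generated by $P$ and $\mathcal F$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:rokhlin}]
We work on $X\times[0,1]^G$, with points $(x,u)$ and the shift
$(gu)(g')=u(g'g)$. Partition $X$ into $N(\eps_j)$ Borel sets of diameter at
most $\eps_j$. Let $\zeta_j$ record the piece containing $x$ if $u(e)<t_j$,
and a blank otherwise. Then $H(\zeta_j\mid u)\le t_j\log N(\eps_j)$. Let
$\mathcal F$ be the invariant $\sigma$-algebra generated by $u$ and all the
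$\zeta_j$. If $P_1,P_2,\dots$ are finite partitions generating the Borel sets
of $X$, then (R1) and (R2) give
\[
 \hrok(X,\mu)\le\tau+\sum_ih(P_i\mid\mathcal F).
\]
Hence $h(P\mid\mathcal F)=2c>0$ for some finite partition $P$ of $X$.

Choose a compact subset of each atom of $P$. Let $X_0$ be the union of these
subsets, and put $P'=\{X_0\}\cup\{A\setminus X_0:A\in P\}$. Take $\mu(X_0)$
so close to $1$ that $H(P')<c$. There is $\delta_0>0$ such that points in the
same atom of $P'$ and in different atoms of $P$ are more than $\delta_0$
apart. Let $\mathcal F'$ be generated by $\mathcal F$ and the translates of
$P'$. By (R2) and (R3),
\begin{equation}\label{eq:naive}
 H(P^F\mid\mathcal F')\ge c|F|\qquad\text{for all finite }F\subseteq G.
\end{equation}
Choose $\gamma>0$ such that, for all $n$, a ball of normalized Hamming radius
$2\gamma$ in the set of words of length $n$ over $P$ has at most $e^{cn/2}$
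elements. Put $\delta=\min(\delta_0,\gamma)$.

Let $\nu$ be the conditional law of $x$ given $\mathcal F'$, and let $(s_i)$
be injective. As in Section~\ref{sec:sofic}, almost surely
$\diam(g\supp\nu)\le\eps_j$ whenever $u(g)<t_j$, so $\supp\nu$ satisfies
\eqref{eq:close}. Let $\Delta_n(x,x')$ be the proportion of $i\le n$ for
which $P$ separates $s_ix$ from $s_ix'$, and put
\[
 B_n=\bigl\{x:\nu\{x':\Delta_n(x,x')\le\gamma\}\le1/n\bigr\}.
\]
A subset of $X\setminus B_n$ with mutual $\Delta_n$-distances greater than
$2\gamma$ has at most $n$ points. Taking a maximal one, we see that
$X\setminus B_n$ meets at most $ne^{cn/2}$ atoms of $P^{\{s_1,\dots,s_n\}}$.
Thus \eqref{eq:naive} gives
\[
 cn\le\log2+\log n+cn/2+n\log|P|\cdot\E\,\nu(B_n).
\]
By Fatou's lemma, $B=\limsup_nB_n$ has $\nu(B)>0$ with positive probability.

Fix such a realization, chosen so that the almost sure properties of $\nu$
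also hold. If $x\in B$, then for $\nu$-almost every $x'$ we have
$\Delta_n(x,x')>\gamma$ infinitely often. Also, $\nu$ is carried by a single
atom of $g^{-1}P'$ for each $g$. So for $(\nu|_B)^{\otimes2}$-almost every
$(x,x')$,
\[
 |\{i\le n:\rho(s_ix,s_ix')>\delta_0\}|>\gamma n
 \qquad\text{for infinitely many }n .
\]
This condition defines a $G_\delta$ set that is dense in the square of
$\supp(\nu|_B)$ and misses the diagonal. Hence $\supp(\nu|_B)$ is perfect,
and Mycielski's theorem provides $K$.
\end{proof}

\section{A counterexample for positive Rokhlin entropy}\label{sec:counter}

The subshift will be a Tanner-type code on a tree, with local constraints of
unbounded size. Parity-check subshifts were used for a different purpose by
Austin, Bowen and Shriver \cite{ABS}. To bound Rokhlin entropy from below we
adapt Bowen's functional $F$, its monotonicity under splittings, and its
value on Markov chains \cite{Bow1,Bow2}. The additional point is to evaluate
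$F$ partway through the decoding of a generator, where it has to cross a
barrier, like the potential function in iterative decoding.

Throughout this section $\eps=1/256$, $\Gamma_k=(\mathbb Z/2)^k$ and
$N_k=2^k$.

\subsection{The local codes}

\begin{lemma}\label{lem:code}
There is $b>0$ such that, for all large $k$, with $N=N_k$, some set
$C_k\subseteq(\mathbb Z/2)^{\Gamma_k}$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It is invariant under translation by $\Gamma_k$ and under addition of
affine functions $\Gamma_k\to\mathbb Z/2$.
\item Its distinct words differ in at least $bN$ places.
\item $|C_k|\ge\frac12e^{-\eps N}2^N$.
\item $\pi(C_k)\le6e^{-\eps N}$ for every product probability measure $\pi$
all of whose atoms have mass at most $(3/4)^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0<b<1/8$ so that Hamming balls of radius $bN$ have at most
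$e^{\eps N/2}$ points. The operations in (a) form a group of $2N^2$
isometries. Call a word, and its orbit, \emph{good} if every nonidentity
element of this group moves it by at least $bN$. Adding a nonzero affine
function moves every word by at least $N/2$. Any other nonidentity element
moves a uniformly random word by at least a sum of $N/2$ independent fair
bits. So all but a proportion $o(1)$ of the words are good.

Select each good orbit independently with probability $r=e^{-\eps N}$, and
let $C'$ be the union of the selected orbits. Obtain $C_k$ by discarding each
selected orbit at distance less than $bN$ from another one. Then (a) and (b)
hold. A good word lies in $C_k$ with probability at least
$r(1-re^{\eps N/2})$. Hence $\E|C_k|\ge\frac34r2^N$ for large $k$, and (c)
holds with probability at least $r/4$.

Given $\pi$ as in (d), round its $2N$ one-coordinate probabilities up to
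multiples of $N^{-2}$. The resulting product weight $\pi'\ge\pi$ has total
mass at most $(1+2N^{-2})^N\le2$, and its atoms have mass at most
$2(3/4)^N$. There are at most $(N^2+1)^{2N}$ such weights. The variable
$\pi'(C')$ has mean at most $2r$ and is a sum of independent variables with
values in $[0,M]$, where $M=4N^2(3/4)^N$. Therefore
$\E e^{\pi'(C')/M}\le e^{4r/M}$, and $\Pp(\pi'(C')>6r)\le e^{-2r/M}$. Since
$r/M$ grows exponentially in $N$, a union bound shows that (d) fails with
probability less than $r/4$ for large $k$.
\end{proof}

\subsection{The subshift}
Fix $k_0\ge11$ such that the lemma holds for $k\ge k_0$, and let
$G=\mathop{*}_{k\ge k_0}\Gamma_k$. This group is residually finite, since it
retracts onto the virtually free groups
$G_T=\mathop{*}_{k_0\le k\le T}\Gamma_k$. Let $G$ act on $\{0,1\}^G$ by
$(gx)(h)=x(hg)$, and put
\[
 X=\{x:(x(\gamma g))_{\gamma\in\Gamma_k}\in C_k
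 \text{ for all }g\in G,\ k\ge k_0\}.
\]
Let $\alpha$ be the partition according to $x(e)$.

Joining each $g\in G$ to all the cosets $\Gamma_kg$ produces a tree. Define
$\mu$ by choosing $x(e)$ uniformly and moving outwards, filling each coset
with a uniform codeword conditioned on the one symbol already present. By
Lemma~\ref{lem:code}(a), any two coordinates of a uniform word of $C_k$ are
independent fair bits. In particular the resulting Markov measure does not
depend on the starting vertex, so it is invariant.

\begin{lemma}\label{lem:mix}
The measure $\mu$ is mixing and essentially free. Let
$P_kf(x)=N_k^{-1}\sum_{\gamma\in\Gamma_k}f(\gamma x)$. If $f$ is a real
function of finitely many coordinates with mean zero, then
$\sum_k\|P_kf\|_2^2\le4\|f\|_2^2$.
\end{lemma}

\begin{proof}
Any finite subset of $G$ lies in a finite connected union $B$ of cosets. For
all but finitely many $g$, the sets $B$ and $Bg$ are disjoint. The path
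between them then passes through a coset belonging to neither, entering and
leaving it at two distinct elements. The symbols at these elements are
independent. By the Markov property, $x|_B$ and $x|_{Bg}$ are independent.
This proves mixing.

Suppose that $g\ne e$ and $\mu(\Fix g)>0$. By mixing,
$\mu(\Fix g\cap h\Fix g)>0$ for some $h\ne e$ in a free factor that does not
occur in $g$. Then $ghgh^{-1}$ has infinite order and fixes a set of positive
measure pointwise. That set has a subset of measure strictly between $0$ and
$1$, which contradicts mixing.

The positive definite function $\phi(g)=\int f(gx)f(x)\,d\mu$ has finite
support. Taking the square root of convolution by $\phi$, we obtain
$\psi\in\ell^2(G)$ with $\phi(g)=\sum_h\psi(gh)\overline{\psi(h)}$. Thus
$\|\psi\|_2=\|f\|_2$ and
\[
 \|P_kf\|_2^2=\frac1{N_k}\sum_{\gamma\in\Gamma_k}\phi(\gamma)
 =\sum_{D\in\Gamma_k\backslash G}\frac1{N_k}
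 \Bigl|\sum_{h\in D}\psi(h)\Bigr|^2 .
\]
If $h_D$ is the element of $D$ nearest to $e$, the term indexed by $D$ is at
most $2N_k^{-1}|\psi(h_D)|^2+2\sum_{h\in D\setminus\{h_D\}}|\psi(h)|^2$. Each
$h$ equals $h_D$ for at most one coset of each type, and lies in
$D\setminus\{h_D\}$ for at most one coset altogether. Summing gives the bound
$(2\sum_kN_k^{-1}+2)\|\psi\|_2^2\le4\|f\|_2^2$.
\end{proof}

\subsection{An entropy barrier}
Fix $T\ge k_0$. In this subsection, $j$ and $k$ range over
$\{k_0,\dots,T\}$. Call a finite partition \emph{local} if it depends on
finitely many coordinates, all in $G_T$. For such a partition, put
\[
 F(\xi)=H(\xi)-\sum_k\Bigl(H(\xi)-\frac1{N_k}H(\xi^{\Gamma_k})\Bigr)
 \le H(\xi).
\]
We have
\begin{equation}\label{eq:move}
 F(\xi')\le F(\xi)\qquad
 \text{whenever }\xi\le\xi'\le\xi^{\Gamma_k}\text{ for some }k .
\end{equation}
Indeed, $\xi'^{\,\Gamma_k}=\xi^{\Gamma_k}$, so the $k$th summand increases by
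exactly $H(\xi')-H(\xi)$. No other summand decreases, because
$H(\xi'^{\,\Gamma_j}\mid\xi^{\Gamma_j})\le N_jH(\xi'\mid\xi)$.

Let $B_n\subseteq G_T$ be the set of reduced words with at most $n$
syllables. It can be built from $\{e\}$ by adding one element at a time, each
new element being of the form $g\gamma$, with $g$ already present and
$\gamma$ in some $\Gamma_k$.

\begin{lemma}\label{lem:markov}
Every local partition $\xi$ satisfies $F(\alpha\vee\xi)\ge F(\alpha)$.
\end{lemma}

\begin{proof}
Choose $n\geq1$ with $\xi\le\alpha^{B_n}$. Adding the elements of $B_n$ one
at a time and using \eqref{eq:move} gives
$F(\alpha\vee\xi)\ge F(\alpha^{B_n})$. Let $B^j$ be the set of words in $B_n$
whose last syllable lies in $\Gamma_j$, and put
$b_j=H(\alpha^{B^j}\mid\alpha)$. The set $B_n\Gamma_k$ is the disjoint union
of $\Gamma_k$ and the branches $B^j\gamma$, with $j\ne k$ and
$\gamma\in\Gamma_k$. By the Markov property,
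\[
 H(\alpha^{B_n})=H(\alpha)+\sum_jb_j,\qquad
 H(\alpha^{B_n\Gamma_k})=H(\alpha^{\Gamma_k})+N_k\sum_{j\ne k}b_j .
\]
Substituting these expressions gives $F(\alpha^{B_n})=F(\alpha)$.
\end{proof}

\begin{lemma}\label{lem:barrier}
If $\xi$ is local and $\frac1{64}\le\MI(\alpha;\xi)\le\frac1{32}$, then
$F(\xi)\ge\frac1{256}$.
\end{lemma}

\begin{proof}
Write $\iota=\MI(\alpha;\xi)$ and
$L_k=\iota-N_k^{-1}\MI(\alpha^{\Gamma_k};\xi^{\Gamma_k})$. By
Lemma~\ref{lem:markov},
\begin{equation}\label{eq:loss}
 F(\xi)\ge F(\xi)+F(\alpha)-F(\alpha\vee\xi)=\iota-\sum_kL_k .
\end{equation}
Let $p=\mu(x(e)=1\mid\xi)$ and $f=|2p-1|$. Pinsker's inequality gives
$\E f^2\le2\iota\le1/16$, so $\E f\le1/4$. By Chebyshev's inequality and
Lemma~\ref{lem:mix},
\begin{equation}\label{eq:heavy}
 \sum_k\mu(P_kf>1/2)\le16\sum_k\|P_k(f-\E f)\|_2^2\le128\,\iota .
\end{equation}

Fix $k$ and put $N=N_k$. Let $\pi_x$ be the product measure on
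$\{0,1\}^{\Gamma_k}$ whose coordinate $\gamma$ equals $1$ with probability
$p(\gamma x)$. It is $\xi^{\Gamma_k}$-measurable, and
$\E[-\log\pi_x(x|_{\Gamma_k})]=NH(\alpha\mid\xi)$. Since
$x|_{\Gamma_k}\in C_k$, Gibbs' inequality, applied to $\pi_x$ conditioned on
$C_k$, gives
\[
 H(\alpha^{\Gamma_k}\mid\xi^{\Gamma_k})\le NH(\alpha\mid\xi)+\E\log\pi_x(C_k).
\]
As $H(\alpha)=\log2$ and $H(\alpha^{\Gamma_k})=\log|C_k|$, this says that
\[
 L_k\le\frac1N\,\E\log\frac{2^N\pi_x(C_k)}{|C_k|}.
\]
The largest atom of $\pi_x$ has mass
$\prod_\gamma\frac{1+f(\gamma x)}2\le\bigl(\frac{1+P_kf(x)}2\bigr)^N$. If
$P_kf(x)\le1/2$, the logarithm above is at most $\log12$, by
Lemma~\ref{lem:code}(c) and (d). It is always at most $\eps N+\log2$, by (c).
Thus $L_k\le N_k^{-1}\log12+\eps\,\mu(P_kf>1/2)$. Combining this with
\eqref{eq:loss} and \eqref{eq:heavy},
\[
 F(\xi)\ge\iota-128\eps\iota-2^{1-k_0}\log12
 \ge\frac1{128}-\frac1{256}=\frac1{256}.\qedhere
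\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
By Lemma~\ref{lem:mix}, $\mu$ is mixing and essentially free. Suppose that
$\hrok(X,\mu)<1/256$. As $\mu$ is ergodic, there is a countable generating
partition of entropy less than $1/256$. Coarsen it to a finite partition and
approximate the atoms by clopen sets. This gives $T$, $n$ and a local
partition $\beta$ with
\[
 H(\beta)<1/256,\qquad \MI(\alpha;\beta^{B_n})>1/32 .
\]
Build $B_n$ one element at a time, and follow the partitions $\beta^B$ for
the intermediate sets $B$. The quantity $\MI(\alpha;\beta^B)$ starts below
$1/256$ and increases by at most $H(\beta)$ at each step. So it lies in
$[1/64,1/32]$ for some $B$. Lemma~\ref{lem:barrier} and \eqref{eq:move} then
give
\[
 1/256\le F(\beta^B)\le F(\beta)\le H(\beta)<1/256,
\]
a contradiction.

It remains to construct the sequence. Choose $y_k\in G$, $k\ge k_0$, so that
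each element of $G$ occurs for all $k$ in some infinite arithmetic
progression. Let $(s_i)$ list the cosets $\Gamma_ky_k$ in order of $k$,
omitting elements already listed. Let $x\ne x'$ be points of $X$, say
$x(g)\ne x'(g)$, and let $a$ be the difference of the progression for $g$.
For every large $n$ there is $k$ with $y_k=g$ and $2^{k+1}\le n<2^{k+1+a}$.
Then $\Gamma_kg\subseteq\{s_1,\dots,s_n\}$. By Lemma~\ref{lem:code}(b), $x$
and $x'$ differ in at least $b2^k\ge b2^{-a-1}n$ places of this coset. At
each such place $s_i$, the points $s_ix$ and $s_ix'$ lie in different atoms
of $\alpha$. These atoms are a positive distance apart, which proves the
theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
A free action of a free product of finite groups generates a treeable
equivalence relation, and treeable p.m.p.\ equivalence relations are sofic
\cite{EL,Pau}. Hence $h_{\Sigma_0,\mu}(X,G)\ge0$ for some sofic approximation
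$\Sigma_0$. Let $\Sigma$ be the product of $\Sigma_0$ with a divisible sofic
approximation given by Proposition~\ref{prop:div}. Microstates for $\mu$ pull
back to the product, so $h_{\Sigma,\mu}(X,G)\ge0$. Since $\Sigma$ is
divisible, Theorems~\ref{thm:mean} and~\ref{thm:counter} force
$\htop(X,G)\le0$. Finally, $h_{\Sigma,\mu}(X,G)\le\htop(X,G)$ by the
variational principle \cite{KL11}.
\end{proof}

\end{document}
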